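# Homotopy types of Stein Oka manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We answer negatively the question whether every finite CW complex is homotopy equivalent to a Stein Oka manifold, equivalently to an elliptic Stein manifold. The complex $S^1\vee S^1$ is a counterexample, because every finitely generated subgroup of the fundamental group of such a manifold has subexponential growth. Conversely, every connected, countable, finite-dimensional CW complex with finitely generated virtually nilpotent fundamental group has a Stein Oka model. Together these results decide the realization problem for every finite complex whose fundamental group is not of intermediate growth.

## 1. Introduction

A complex manifold $Y$ is *Oka* if every holomorphic map to $Y$ from a neighbourhood of a compact convex set $Q\subset\mathbb C^d$ is a uniform limit on $Q$ of entire maps. For Stein manifolds this is equivalent to Gromov's ellipticity [F].

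Gromov asked whether such flexible manifolds realize all finite homotopy types [G2, 0.7.B″]. The Stein version of the question arises in the work of Haus and Quick on Hodge filtered cohomology [HQ, §2.9]. Their approach to uniqueness requires representing spaces that can be approximated by manifolds which are both Stein and Oka. Their only example is complex $K$-theory. They record as open the problem whether Stein Oka manifolds realize the homotopy types of all smooth manifolds.

### Previous results

Guo, Kusakabe and Wang [GKW] recently proved that every countable finite-dimensional CW complex is homotopy equivalent to an Oka manifold. Their proof uses the local characterization of Oka manifolds by An, Du, Guo, Wang and Xie [ADGWX]. They leave the Stein case open as Problem 6.10. They also show that it is equivalent to Ritter's question [R]: does every Stein manifold embed properly into an elliptic Stein manifold by a homotopy equivalence?

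Restrictions on fundamental groups are known in compact and algebraic settings. Compact Kähler Oka manifolds have virtually abelian fundamental groups [OAI, GKW]. Special quasi-projective manifolds have virtually two-step nilpotent ones [JL]. To my knowledge, no restriction was known for general Stein Oka manifolds, and realization was unknown even for simply connected finite complexes.

### New results

We write psh for plurisubharmonic.

**Theorem A.** *Let $X$ be a Kähler manifold with a smooth psh exhaustion function, for example a Stein or compact Kähler manifold. Let $Z\to X$ be a connected Galois covering with group $\Gamma$. If some finitely generated subgroup of $\Gamma$ has exponential growth, then $Z$ carries a nonconstant bounded psh function.*

*Consequently, every finitely generated subgroup of the fundamental group of a Stein Oka manifold has subexponential growth.*

**Theorem B.** *Let $K$ be a connected, countable, finite-dimensional CW complex whose fundamental group is finitely generated and virtually nilpotent. Then $K$ is homotopy equivalent to a Stein Oka manifold.*

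By Gromov's theorem [G1], a finitely generated group of subexponential growth is either virtually nilpotent or of intermediate growth. This gives the following classification.

**Corollary C.** *Let $K$ be a connected finite CW complex such that $\pi_1(K)$ is not of intermediate growth. Then $K$ is homotopy equivalent to a Stein Oka manifold if and only if $\pi_1(K)$ is virtually nilpotent.*

The hypothesis holds if $\pi_1(K)$ is linear, virtually solvable or word-hyperbolic. The case of intermediate growth is not decided here. As far as I know, no finitely presented group of intermediate growth has been found.

Thus the problem in [HQ], Problem 6.10 of [GKW] and Ritter's question all have negative answers, and all have positive answers in the simply connected case. A closed surface, for example, has a Stein Oka model exactly when its Euler characteristic is nonnegative.

The approximations wanted in [HQ] nevertheless exist. Let $E$ be a spectrum with finitely generated homotopy groups, such as $MU$. Applying Theorem B to skeleta shows that each component of $\Omega^\infty\Sigma^kE$ receives a $d$-connected map from a Stein Oka manifold, for every $d$.

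Both hypotheses on $X$ in Theorem A are needed. Compact quotients $SL_2(\mathbb C)/\Gamma$ are Oka, and there are Oka domains in $\mathbb C^5$ with any countable fundamental group [GKW]. Nor can "psh" be replaced by "holomorphic" in the conclusion [LZ].

Theorem A uses only classical results. Theorem B also uses one theorem from a recent preprint, stated as (O3) in §3.

## 2. Proof of Theorem A

The proof compares a volume bound with a Harnack inequality. The volume bound uses an envelope of the kind familiar from Hele-Shaw flow [RW].

Let $n=\dim X$, and let $\rho\ge0$ be a smooth psh exhaustion. After adding $dd^c(\rho^2)$ to the Kähler form $\omega$, we have $d\rho\wedge d^c\rho\le\omega$. In particular $\omega$ is complete. Pull $\rho$ and $\omega$ back to $Z$, and measure volume by $\omega^n$.

Let $\mathcal P$ be the set of $\omega$-psh functions $u\le0$ on $Z$. It is $\Gamma$-invariant. Fix a closed coordinate ball $B\subset Z$ whose $\Gamma$-translates are pairwise disjoint.

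**Lemma 2.1.** *There is a constant $C$ such that for every $\tau\ge1$ some $u\in\mathcal P$ satisfies*
$$u\le-\tau\ \text{ on }B,\qquad \operatorname{vol}\{u<0\}\le C\tau^n .$$

*Proof.* Fix a smooth $\chi:Z\to[0,1]$ with compact support $T$ and with $\chi=1$ on $B$. Put $\varphi=-\tau\chi$ and
$$u=\sup\{v\in\mathcal P: v\le\varphi\}.$$
Since $\varphi$ is continuous, the upper regularization of $u$ is a competitor. Hence $u\in\mathcal P$ and $-\tau\le u\le\varphi$.

*Step 1: $u$ has compact support.* Choose a smooth nondecreasing $\kappa:\mathbb R\to[-1,0]$, equal to $-1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For large $R$, the function $v_1=\tau\kappa(\rho/R)$ is $\omega$-psh and equals $-\tau$ on $T$.

Put $Z_0=\{\rho<3R\}\subset Z$. Choose $0\le\beta\in C_c^\infty(Z)$ with $\sum_\gamma\beta\circ\gamma^{-1}=1$ on $Z_0$. Fix $z_0\in Z$, write $|\gamma|=\operatorname{dist}(z_0,\gamma z_0)$, and set
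$$f=\sum_{\gamma\in\Gamma}|\gamma|\;\beta\circ\gamma^{-1}.$$
For any $\gamma_0$, on $Z_0$ we have
$$f-|\gamma_0|=\sum_\gamma(|\gamma|-|\gamma_0|)\,\beta\circ\gamma^{-1}.$$
At points of $\gamma_0(\operatorname{supp}\beta)$, only terms with $\gamma_0^{-1}\gamma$ in a fixed finite set contribute, and their coefficients are bounded in modulus by $|\gamma_0^{-1}\gamma|$. So $df$ and $dd^cf$ are bounded on $Z_0$. By completeness, the sets $Z_0\cap\{f\le c\}$ are relatively compact in $Z$.

For large $R'$, the function $v_2=\tau\kappa(f/R')$ is therefore $\omega$-psh on $Z_0$ and equals $-\tau$ on $T$. The function $\max(v_1,v_2)$ vanishes where $\rho\ge2R$, so it belongs to $\mathcal P$. It is at most $\varphi$ and has compact support. Hence $u$ has compact support.

*Step 2: the volume bound.* Let $\mu=(\omega+dd^cu)^n$. We use two standard facts of Bedford–Taylor theory [BT, GZ]. First, by balayage, $\mu$ vanishes on $\{u<\varphi\}$. Second, if $a\le b$ are locally bounded psh functions, then $(dd^ca)^n\le(dd^cb)^n$ on $\{a=b\}$.

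Let $g$ be a local potential of $\omega$. Taking $a=g+u$ and $b=g$ gives
$$\mu\le\omega^n\quad\text{on }\{u=0\}.$$
Choose $c\ge1$ with $-c\omega\le dd^c\chi\le c\omega$. Taking $a=c\tau g+u$ and $b=c\tau g+\varphi$ gives
$$\mu\le(dd^ca)^n\le(2c\tau)^n\omega^n\quad\text{on }\{u=\varphi\}.$$

The measure $\mu-\omega^n$ is $dd^c$ of a compactly supported current, so it has total mass zero. For a relatively compact open set $D\supset\operatorname{supp}u$ we obtain
$$\operatorname{vol}D=\mu(D)\le\operatorname{vol}(D\cap\{u=0\})+(2c\tau)^n\operatorname{vol}T .$$
This is the required bound. ∎

Now assume that all bounded psh functions on $Z$ are constant. By exponentiation, so are all psh functions bounded above.

**Lemma 2.2.** *Let $S\subset\Gamma$ be finite and $0<\theta<1$. There is $\tau_0\ge1$ such that, for all $u\in\mathcal P$, $\tau\ge\tau_0$ and $s\in S$,*
$$\sup_Bu\le-\tau\quad\Longrightarrow\quad\sup_{sB}u\le-\theta\tau .$$

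*Proof.* Otherwise there are $s\in S$, $\tau_j\to\infty$ and $u_j\in\mathcal P$ such that $v_j=u_j/\tau_j$ satisfies $\sup_Bv_j\le-1$ and $\sup_{sB}v_j>-\theta$. We have $v_j\le0$ and $dd^cv_j\ge-\omega/\tau_j$.

Since $Z$ is connected and $\sup_{sB}v_j$ is bounded below, a subsequence converges in $L^1_{\rm loc}$ to a psh function $v\le0$. This function is constant, and its value is at most $-1$ because of the bound on $B$. Hartogs' lemma gives $\limsup_j\sup_{sB}v_j\le-1$, a contradiction. ∎

Let $S\ni1$ be a finite symmetric subset of $\Gamma$, and let $\ell\ge1$. Take $u$ from Lemma 2.1 with $\tau=\tau_0\theta^{-\ell}$. Applying Lemma 2.2 successively to the translates $u\circ\gamma$ gives $u\le-\tau_0$ on $\gamma B$ for all $\gamma\in S^\ell$. Therefore
$$|S^\ell|\operatorname{vol}B\le C\tau_0^n\,\theta^{-n\ell}.$$
Thus $\limsup_\ell|S^\ell|^{1/\ell}\le\theta^{-n}$ for every $\theta<1$. The group generated by $S$ has subexponential growth, which proves the first assertion.

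If $X$ is connected and Oka, so is its universal cover $Z$. Any two points of $Z$ then lie on an entire curve, by (O1) below. Bounded psh functions on $Z$ are therefore constant, and the second assertion follows. ∎

## 3. Theorem B: reduction and tools

We use the following facts.

- **(O1)** Let $Y$ be Oka, $S$ Stein, and $S'\subset S$ a closed complex submanifold, possibly empty. A continuous map $S\to Y$ that is holomorphic on $S'$ is homotopic rel $S'$ to a holomorphic map [F, Theorem 5.4.4].
- **(O2)** Complex homogeneous manifolds are Oka. The Oka property passes to products and to total spaces of vector bundles, and both up and down coverings [F, Chapter 5].
- **(O3)** A connected complex manifold is Oka if the complement of some proper closed analytic subset is Oka [ADGWX, Theorem 1.9].
- **(D)** Let $L$ be a holomorphically convex compact set in a Stein manifold $S$ with a Hermitian metric, and let $N$ be a neighbourhood of $L$. There is a constant $c$ such that, if $g\in C^\infty(N)$ and $|\bar\partial g|\le\eta$ with $\eta>0$, then some $h\in\mathcal O(S)$ satisfies $|h-g|\le c\eta$ on $L$. This follows from Hörmander's estimates, interior estimates and the Oka–Weil theorem [H].

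On $\mathbb C^m$ we use the maximum norm. We shall prove a statement more general than Theorem B.

**Theorem 3.1.** *Let $K$ be a connected, countable, finite-dimensional CW complex. Suppose some map from $K$ to a connected Stein Oka manifold $A$ induces an isomorphism on $\pi_1$. Then $K$ is homotopy equivalent to a Stein Oka manifold.*

*Proof that Theorem 3.1 implies Theorem B.* Choose a torsion-free nilpotent normal subgroup $\Gamma_0$ of finite index in $\Gamma=\pi_1(K)$, and put $F=\Gamma/\Gamma_0$. Let $N$ be the complex Malcev completion of $\Gamma_0$. Then $N/\Gamma_0$ is aspherical and homogeneous. It is an iterated principal $\mathbb C^*$-bundle, hence Stein.

The homogeneous affine manifold $V=GL_{l+|F|}(\mathbb C)/GL_l(\mathbb C)$ is $2l$-connected, and $F\subset GL_{|F|}(\mathbb C)$ acts freely on it. So
$$\bigl((N/\Gamma_0)^F\times V\bigr)/F$$
is Stein and Oka, with fundamental group $\Gamma_0^F\rtimes F$. By the Krasner–Kaloujnine theorem this group contains $\Gamma$.

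The corresponding covering $A$ is Stein and Oka, with $\pi_1(A)=\Gamma$ and $\pi_i(A)=0$ for $2\le i\le2l$. For large $l$, obstruction theory gives the required map $K\to A$. ∎

The proof of Theorem 3.1 has three stages:

1. We construct an Oka open set $\Omega\subset A\times\mathbb C^b$ with very thin complement, having $K$ as a homotopy retract (§§4–5).
2. We use the thinness to replace $\Omega$ by a Stein Oka manifold (§6). This is an analytic substitute for Jouanolou's trick.
3. We show that homotopy retracts of Stein Oka manifolds have Stein Oka models (§7).

From now on $\Gamma=\pi_1(A)$, and $\varpi:\tilde A\to A$ is the universal covering. For $U\subset A$ write $\tilde U=\varpi^{-1}(U)$.

Call an open set $U\subset A$ *admissible* if there is a chain
$$A=U_0\supset U_1\supset\dots\supset U_r=U,\qquad U_{i+1}=\{f_i\ne0\},\quad 0\not\equiv f_i\in\mathcal O(U_i).$$
Such a set is Stein, connected and dense. The functions $f_i$ may have essential singularities along $A\setminus U_i$. The next lemma expresses the thinness of the complement.

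**Lemma 3.2.** *Let $U$ be admissible, let $A_0\subset A$ and $C\subset U$ be compact, and let $0<\varepsilon<1$. There are arbitrarily small $\delta\in(0,1)$ for which some $p\in\mathcal O(A)$ satisfies*
$$|p|\le1\ \text{on }A_0,\qquad |p|\le\delta\ \text{on }A_0\setminus U,\qquad |p|\ge\delta^\varepsilon\ \text{on }C .$$

*Proof.* One pair $(p,\delta)$ suffices, since we can take powers. We induct on the length of the chain. For $U=A$ take $p=1$.

Let $U=\{f\neq0\}\subset U'$, where the lemma holds for $U'$. We may assume that $A_0$ is holomorphically convex and contains $C$. Choose a relatively compact open set $N\supset A_0$, and take $(p_0,\delta_0)$ for the data $(U',\overline N,C,\varepsilon/4)$.

Let $\chi:\mathbb C\to[0,1]$ be smooth, equal to $0$ near $\{|\zeta|\le\delta_0\}$ and to $1$ on $\{|\zeta|\ge\delta_0^{1/2}\}$. The support of $\chi(p_0)$ in $\overline N$ is a compact subset of $U'$. So
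$$g_k=\chi(p_0)\,f\,p_0^k$$
is smooth on $N$, is bounded independently of $k$, and vanishes on $N\setminus U$. Moreover $|\bar\partial g_k|=O(\delta_0^{k/2})$ on $N$, and $|g_k|\ge(\min_C|f|)\,\delta_0^{k\varepsilon/4}$ on $C$.

By (D) there are $h_k\in\mathcal O(A)$ with $h_k-g_k=O(\delta_0^{k/2})$ on $A_0$. For a large constant $c$ and then large $k$, the pair $p=h_k/c$, $\delta=\delta_0^{k/3}$ has the required properties. ∎

## 4. Removing topological obstructions

We regard $\Gamma$-modules as local systems on $A$ and use obstruction theory with local coefficients [Ba]. The next lemma is a twisted, relative analogue of a theorem of Benoist [Be]. That paper also combines the Oka principle with downward induction on the degree.

**Lemma 4.1.** *Let $U$ be admissible and $M\subset U$ a nonempty closed complex submanifold. Let $\Pi$ be a $\Gamma$-module and $c\in H^j(U,M;\Pi)$ with $j\ge2$. Then $c$ restricts to zero in $H^j(U^\circ,M;\Pi)$ for some admissible $U^\circ$ with $M\subset U^\circ\subset U$.*

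*Proof.* We use downward induction on $j$. For $j>2\dim A$ the group vanishes. A simplicial cocycle representing $c$ takes countably many values, so we may assume that $\Pi$ is countable.

*Reduction to spheres.* Let $E=\tilde A\times_\Gamma K(\Pi,j)$, and identify $A$ with the zero section of $E\to A$. The class $c$ is pulled back from the universal class by a map $(U,M)\to(E,A)$ over $A$.

Put $W=A\vee\bigvee_{\mathbb N}S^j$. Map $W$ to $E$ by the identity on $A$ and by generators of $\Pi$ on the spheres. This map is $j$-connected, so its homotopy fibre is $(j-1)$-connected.

The successive obstructions to lifting $U\to E$ to $W$, rel $M$, therefore have degree at least $j+1$. Their coefficients are $\Gamma$-modules, and they are natural under restriction. By induction we can kill each in turn by shrinking $U$, and only finitely many degrees occur. So we may assume that $c$ is pulled back by a map $(U,M)\to(W,A)$.

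*An Oka target.* In $A'=A\times\mathbb C^j$ choose countably many disjoint balls, and in each an open set homotopy equivalent to $S^{j-2}$. Let $V$ be the union of these open sets. Put
$$T=(A'\times\mathbb C)\cup(V\times\mathbb P^1)\subset A'\times\mathbb P^1,\qquad D=V\times\{\infty\}.$$
Then $D$ is a closed hypersurface in $T$, and $T\setminus D=A'\times\mathbb C$ is Oka. By (O3), $T$ is Oka.

The inclusion $V\to A'$ is null-homotopic, so
$$(T,T\setminus D)\simeq\bigl(A\vee(V_+\wedge S^2),A\bigr)\simeq\Bigl(A\vee\bigvee_{\mathbb N}(S^j\vee S^2),\,A\Bigr).$$
The last pair retracts onto $(W,A)$. Hence $c$ is pulled back by a map $g:(U,M)\to(T,T\setminus D)$.

Apply (O1) first to $M\to T\setminus D$, extend the homotopy to $U$, and then apply (O1) to $U\to T$ rel $M$. We may thus assume that $g$ is holomorphic. The analytic set $g^{-1}(D)$ is disjoint from $M$. By Cartan's Theorem B, some $f\in\mathcal O(U)$ equals $0$ on $g^{-1}(D)$ and $1$ on $M$. The map $g$ sends $U^\circ=\{f\ne0\}$ into $T\setminus D$, so $c$ vanishes on $(U^\circ,M)$. ∎

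Choose a Stein manifold $M\simeq K$; see [GKW, Remark 2.4]. By (O1), the given map $M\to A$ may be taken holomorphic. Pair it with a proper embedding $M\to\mathbb C^a$, and replace $A$ by $A\times\mathbb C^a$. Now $M$ is a closed submanifold of $A$, and $\pi_1(M)\to\pi_1(A)$ is an isomorphism.

**Proposition 4.2.** *There are admissible sets $U\subset U'$ with $M\subset U'$, and a continuous map $r:U'\to M$, such that $r|_M\simeq\mathrm{id}_M$ and $r\circ\varpi$ is null-homotopic on $\tilde U$.*

*Proof.* We try to lift the classifying map $A\to B\Gamma$ through $M\to B\Gamma$, extending the identity of $M$. The homotopy fibre is the universal cover $\tilde M$. The successive obstructions lie in $H^{i+1}(\,\cdot\,,M;\pi_iM)$ for $i\ge2$. Finitely many applications of Lemma 4.1 give $U'$ and $r$.

The map $r\circ\varpi$ lifts to $\tilde M$. For admissible $U\subset U'$, the successive obstructions to lifting $\tilde U\to\tilde M$ up the Whitehead tower of $\tilde M$ lie in
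$$H^i(\tilde U;\pi_iM)=H^i\bigl(U;\operatorname{Map}(\Gamma,\pi_iM)\bigr),\qquad i\ge2 .$$
The identification is Shapiro's lemma and is natural in $U$. Lemma 4.1, with a point as the submanifold, kills these obstructions one at a time. After degree $2\dim A$ the map is null-homotopic. ∎

## 5. An Oka open set dominating $K$

Fix $U$, $U'$ and $r$ as in Proposition 4.2.

There is an open set $V$ with $M\subset V\subset U'$ that contains the $\mathcal O(A)$-hull of each of its compact subsets. Indeed, take finitely many $g_i\in\mathcal O(A)$ with common zero set $M$. For a sufficiently fast-growing smooth psh exhaustion $\rho$, the set $V=\{\log\sum|g_i|^2+\rho<0\}$ works.

**Lemma 5.1.** *For some $b$, there are disjoint open sets $G_0,G_1$ in $B=A\times\mathbb C^b$ and biholomorphisms over $A$*
$$G_0\cong\tilde A\times\mathbb C^b,\qquad G_1\cong V\times\mathbb C^b,$$
*such that $G=G_0\cup G_1$ contains the $\mathcal O(B)$-hull of each of its compact subsets.*

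*Proof.* The Stein manifold $\Sigma=\tilde A\sqcup A$ covers $A$. A proper embedding $e:\Sigma\to\mathbb C^c$ realizes $\Sigma$ as a closed submanifold of $A\times\mathbb C^c$ that is locally a graph over $A$. By Theorem B there is a holomorphic map $f:A\times\mathbb C^c\to\mathbb C^c$ that vanishes on $\Sigma$ and whose fibre derivative along $\Sigma$ is the identity.

Put $b=2c$, and embed $\Sigma$ in $B$ using $(e,e)$. The automorphism
$$T(x,v,t)=\Bigl(x,\ t,\ \tfrac14\bigl(5t-v-5f(x,t)\bigr)\Bigr)$$
of $B$ fixes $\Sigma$ pointwise. Its fibre derivative there is $\Lambda(v,t)=(t,-v/4)$, which multiplies the norm $\max(|v|,2|t|)$ by exactly $1/2$.

Let $G'$ be the set of $z$ for which $T^kz$ converges to a point $s(z)\in\Sigma$. Near each point of $\Sigma$, the map $T$ contracts the fibre distance to the local sheet of $\Sigma$ by a factor at most $0.6$. So $G'$ is open, and $T^k\to s$ locally uniformly on it. Since $0.6^2<1/2$, the limit
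$$\psi(z)=\lim_k\Lambda^{-k}\bigl(T^kz-s(z)\bigr),$$
with the difference taken in the fibre, also exists locally uniformly. By [RR, Theorem 9.1], $\psi$ maps the basin of each fixed point in its fibre biholomorphically onto $\mathbb C^b$. Hence $(s,\psi):G'\to\Sigma\times\mathbb C^b$ is biholomorphic. Put $G_0=s^{-1}(\tilde A)$ and $G_1=s^{-1}(V)$.

Let $L\subset G$ be compact. The $\mathcal O(B)$-hull of $s(L)$ equals its $\mathcal O(\Sigma)$-hull, so it lies in $\tilde A\sqcup V\subset G$. It therefore has a holomorphically convex compact neighbourhood $N\subset G$. For large $k$ we have $L\subset T^{-k}(N)\subset G$, and $T^{-k}(N)$ is holomorphically convex. ∎

Define the connected open set
$$\Omega=(U\times\mathbb C^b)\cup G_0\cup G_1\ \subset B .$$

**Proposition 5.2.** *$K$ is a homotopy retract of $\Omega$.*

*Proof.* Put $\Omega_1=(U\times\mathbb C^b)\cup G_1$. This set lies over $U'$, so $r\circ\mathrm{pr}_A:\Omega_1\to M$ is defined. It has a right homotopy inverse, given by $M\times\{0\}\subset V\times\mathbb C^b\cong G_1$. On $\Omega_1\cap G_0\cong\tilde U\times\mathbb C^b$ it is null-homotopic. Since $\Omega$ is the homotopy pushout of $\Omega_1\leftarrow\Omega_1\cap G_0\to G_0$, the map extends up to homotopy over $\Omega$. ∎

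**Proposition 5.3.** *$\Omega$ is Oka.*

*Proof.* Let $\tilde\Omega\subset\tilde A\times\mathbb C^b$ be the preimage of $\Omega$. The parametrization of $G_0$ lifts to an open embedding $\Phi(x,y)=(x,\Phi_x(y))$ of $\tilde A\times\mathbb C^b$ into itself. Its image $G^*$ is a component of the preimage of $G$. Put
$$Y=(\tilde U\times\mathbb C^b)\cup G^*.$$

Take a chain $(U_i,f_i)$ defining $U$. The connected open sets $Y_i=Y\cup(\tilde\Omega\cap(\tilde U_i\times\mathbb C^b))$ decrease from $\tilde\Omega$ to $Y$. Each point of the relatively closed set $Y_i\setminus Y_{i+1}$ lies in a component of the preimage of $G$ other than $G^*$. Near such a point, this set is given by $f_i\circ\varpi=0$. By (O3) and (O2), it suffices to show that $Y$ is Oka.

Let $(F,h)$ be a holomorphic map to $Y$ from a neighbourhood of a compact convex set $Q\subset\mathbb C^d$, and let $Q'\supset Q$ be a closed ball. It suffices to approximate $(F,h)$ on $Q$ by maps to $Y$ holomorphic near $Q'$, since iteration then gives entire approximants.

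Choose a compact convex neighbourhood $Q^+$ of $Q$ in the domain of $(F,h)$. As $\tilde A$ is Oka and $Y$ is open, we may assume that $F$ is entire and that $(F,h)(Q^+)\subset Y$.

*The gluing domain.* Choose a smooth convex function $\rho$ on $\mathbb C^d$ with $\rho\le0$ on $Q$ and $\{\rho\le3\}\subset Q^+$. Take an open ball $Q''\supset Q'\cup Q^+$ and $R\ge1$ with $\rho\le R$ on $Q''$. Apply Lemma 3.2 with $\varepsilon=1/(2R)$ and
$$A_0=\varpi F(\overline{Q''}),\qquad C=\{\varpi F(z):z\in Q^+,\ (F,h)(z)\notin G^*\}.$$
The function
$$\lambda=\max\Bigl\{\frac{\log|p\circ\varpi\circ F|}{\log(1/\delta)},\,-1\Bigr\}$$
is continuous and psh on $\mathbb C^d$. Hence the compact sets
$$L=Q'\cap\{\rho+R\lambda\le0\},\qquad N=Q^+\cap\{\lambda\le-1/R\}$$
are polynomially convex. The inequalities for $p$ give
$$Q\cup\{z\in Q':F(z)\notin\tilde U\}\subset L,\qquad (F,h)(N)\subset G^*.$$

Let $D^+=Q''\cap\{\rho+R\lambda<1\}$, a Stein neighbourhood of $L$. Choose a smoothly bounded strongly pseudoconvex open set $D$ with $L\subset D\Subset D^+$. Put
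$$D_0=D\cap\{\rho<3\},\qquad D_1=D\cap\{\rho>2\}.$$
Note that $D_0\cap D_1\subset D^+\cap\{2\le\rho\le3\}\subset N$.

*The gluing.* The map $g=\Phi_F^{-1}(h)$ is holomorphic near $N$. On a neighbourhood of $0$ in $H^\infty(D_0)^b\times H^\infty(D_1)^b$, define the holomorphic map
$$\Psi(a_0,a_1)=\Phi_F^{-1}(h+a_0)-a_1\ \in H^\infty(D_0\cap D_1)^b .$$
Its differential at $0$ is $(a_0,a_1)\mapsto Ja_0-a_1$, where $J$ is an invertible holomorphic matrix near $N$.

This differential is surjective. Indeed, $J$ is the transition matrix of a holomorphic vector bundle on $D^+$, and surjectivity is the Cousin problem with bounds for this bundle on $D_0\cup D_1$. A cutoff depending on $\rho$ reduces it to a $\bar\partial$-equation on $D$ with bounded data. The bundle is a direct summand of a trivial one, so the sup-norm estimate on strongly pseudoconvex domains [HL] solves that equation.

By Oka–Weil, choose a polynomial map $g'$ close to $g$ on $N$. The implicit function theorem gives small $a_0,a_1$ with $\Psi(a_0,a_1)=g'$. Then $h+a_0$ on $D_0$ and $\Phi_F(g'+a_1)$ on $D_1$ define one holomorphic map $h'$ on $D$. It is close to $h$ on $Q$, and $(F,h')(D)\subset Y$.

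Finally approximate $h'$ on $L$ by a polynomial map $h''$. Then $(F,h'')$ sends $L$ into $Y$. It sends $Q'\setminus L$ into $\tilde U\times\mathbb C^b\subset Y$. ∎

## 6. A Stein model of $\Omega$

Put $m=2\dim B+1$, and fix a Hermitian metric on $B$. We first show that every compact subset of $\Omega$ carries an almost holomorphic tube of fixed radius whose holomorphic hull still lies over $\Omega$.

**Lemma 6.1.** *Let $C\subset\Omega$ be compact and $\eta>0$. There are a smooth $\mathbb C^m$-valued map $u$ near $C$ and an $\mathcal O(B\times\mathbb C^m)$-convex compact set $E\subset\Omega\times\mathbb C^m$ such that*
$$|\bar\partial u|\le\eta\ \text{ on }C,\qquad (z,u(z)+t)\in E\ \text{ for }z\in C,\ |t|\le\tfrac14 .$$

*Proof.* Put $P=(A\setminus U)\times\mathbb C^b$, and choose an $\mathcal O(B)$-convex compact set $B_0\supset C$. We first find a holomorphic map $q:B\to\mathbb C^m$ with
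$$|q|<1\ \text{ on }C\cap P,\qquad B_0\cap\{|q|\le1\}\subset G. \tag{1}$$

By Lemma 5.1, the hull of $C\cap P$ lies in $G$. Bishop's lemma on analytic polyhedra [H, Lemmas 5.3.7–5.3.8] gives a holomorphic map $q':B\to\mathbb C^{m-1}$ and a union $W$ of components of $\{|q'|<1\}$ with $C\cap P\subset W\subset G$.

Choose $\sigma\in(0,1)$ with $|q'|<\sigma$ on $C\cap P$. The set $B_0\cap\{|q'|\le\sigma\}$ is holomorphically convex, and its intersection with $W$ is open and closed in it. By Oka–Weil, some $q''\in\mathcal O(B)$ is close to $0$ on this intersection and close to $2$ on the rest. Then $q=(q'/\sigma,q'')$ satisfies (1).

Choose $0<\theta_0<\theta<1$ with $|q|<\theta_0$ on $C\cap P$. Let $\chi:\mathbb C^m\to[0,1]$ be smooth, equal to $0$ on $\{|\zeta|\le\theta_0\}$ and to $1$ on $\{|\zeta|\ge\theta\}$. Take $R\ge2$ with $|q|\le R$ on $C$, and put
$$a=\frac{\log R}{\log(1/\theta)},\qquad\varepsilon=\frac1{4a+2}.$$
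Apply Lemma 3.2 to the projections to $A$ of $B_0$ and of $C\cap\{|q|\ge\theta_0\}$, and regard $p$ as a function on $B$. Let $k$ be the least positive integer with $\theta^k\le\delta^{2\varepsilon}$. Then $R^k\le R\delta^{-2a\varepsilon}$.

With powers taken componentwise, set
$$u=\chi(q)\,q^k/p ,$$
interpreted as $0$ where $|q|<\theta_0$. On $C$ we have
$$|u|\le R\delta^{-1/2},\qquad|\bar\partial u|\le c\,\theta^k\delta^{-\varepsilon}\le c\,\delta^{\varepsilon},\qquad|q^k-pu|\le\delta^{2\varepsilon},$$
with $c$ independent of $\delta$. Define the holomorphically convex compact set
$$E=\bigl\{(z,w):z\in B_0,\ |w|\le R\delta^{-1/2}+1,\ |q(z)^k-p(z)w|\le\tfrac12\bigr\}.$$
For small $\delta$ we have $c\delta^\varepsilon\le\eta$, and $E$ contains the required tube because $|p|\le1$ on $B_0$.

It remains to check that $E$ lies over $\Omega$. Let $(z,w)\in E$. If $z\notin P$, then $z\in\Omega$. If $z\in P$, then for small $\delta$
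$$|q(z)|^k\le\tfrac12+\delta(R\delta^{-1/2}+1)\le1,$$
so $z\in G$ by (1). ∎

### Two principles for increasing unions

The last two constructions build a manifold $X=\bigcup X_k$ from open holomorphic embeddings $X_k\to X_{k+1}$.

*Scheduling.* A *task* consists of:

- an index $k$ and a rational tolerance $\epsilon>0$;
- a convex polytope $Q\subset\mathbb C^d$ with rational vertices, and a closed ball $Q'\supset Q$ about $0$ of integer radius;
- a member $f$ of a fixed countable family that is uniformly dense on $Q$ among the maps to $X_k$ holomorphic near $Q$.

The task is *solved* by a map into some $X_l$, holomorphic near $Q'$, that sends $Q$ into $X_k$ and is $\epsilon$-close to $f$ there, in a fixed metric on $X_k$. There are countably many tasks, so we can treat one at each step and eventually treat them all. If all are solved, every map to $X$ holomorphic near a compact convex set is approximable by maps holomorphic near any given ball. By iteration, $X$ is Oka.

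*Interleaving.* Suppose each embedding $X_k\to X_{k+1}$ is homotopic to a composite $X_k\to C_k\to X_{k+1}$. Suppose also that the composites $C_k\to X_{k+1}\to C_{k+1}$ are homotopic to the inclusions in an exhaustion of a space $C$ by open subsets or by subcomplexes. Comparing mapping telescopes then gives $X\simeq C$.

**Proposition 6.2.** *$\Omega$ is homotopy equivalent to a Stein Oka manifold.*

*Proof.* Put $\mathbf B=B\times\mathbb C^m\times\mathbb C^m$, with coordinates $(z,v,t)$. We construct compact sets $L_k=E_k\times\Delta_k$, where $E_k\subset\Omega\times\mathbb C^m$ is $\mathcal O(B\times\mathbb C^m)$-convex and $\Delta_k$ is a closed polydisc. We also construct automorphisms $H_k$ of $\mathbf B$ with
$$H_k(L_k)\subset X_{k+1}:=\operatorname{int}L_{k+1}.$$
The direct limit of the $X_k$ is the open set
$$X=\bigcup_k(H_{k-1}\circ\dots\circ H_1)^{-1}(L_k)\subset\mathbf B .$$
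It is exhausted by $\mathcal O(\mathbf B)$-convex compact sets, so it is Stein.

Start with any such $L_1$ with nonempty interior, and suppose $L_k$ has been constructed. Regard the map $f$ of the current task as a map to $X_k$. Since $\Omega\times\mathbb C^{2m}$ is Oka, we can approximate $f$ on $Q$ by an entire map $g=(g_1,g_2,g_3)$ into $\Omega\times\mathbb C^{2m}$, with $g(Q)\subset X_k$.

Choose an open set $C_k\Subset\Omega$ containing $g_1(Q')$, the projection of $L_k$, and the $k$-th member of a fixed compact exhaustion of $\Omega$. Choose $R$ with $|v|,|t|<R$ on $L_k\cup g(Q')$, and put $\mu=1/(8R)$. Lemma 6.1, applied to $\overline{C_k}$ and a small $\eta$, gives $u$ and $E_{k+1}$. Put $\Delta_{k+1}=\{|t|\le R\}$.

By (D) there are holomorphic maps $h:B\times\mathbb C^m\to\mathbb C^m$ and $w:\mathbb C^d\to\mathbb C^m$ with
$$|h(z,v)-u(z)|\le c\eta\ \text{ on }E_k,\qquad|w-u\circ g_1|\le c\eta\ \text{ on }Q'.$$
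The constant $c$ depends only on data chosen before $\eta$. Define
$$H_k(z,v,t)=\bigl(z,\ h(z,v)+\mu t,\ v\bigr),\qquad g'=(g_1,\ w+\mu g_3,\ g_2).$$
The map $H_k$ is an automorphism of $\mathbf B$. If $c\eta<1/8$, both $H_k(L_k)$ and $g'(Q')$ lie in the open tube
$$\{z\in C_k,\ |v-u(z)|<\tfrac14,\ |t|<R\}\subset X_{k+1}.$$
Moreover,
$$H_k^{-1}\circ g'=\Bigl(g_1,\ g_2,\ g_3+\frac{w-h(g_1,g_2)}{\mu}\Bigr)$$
is within $2c\eta/\mu$ of $g$ on $Q$. For small $\eta$ the task is solved. Hence $X$ is Oka.

The tube has convex fibres. So $H_k|_{X_k}$ is homotopic in $X_{k+1}$ to the projection $X_k\to C_k$ followed by the section $z\mapsto(z,u(z),0)$. Interleaving gives $X\simeq\Omega$. ∎

## 7. Homotopy retracts

The last step rescales tubular neighbourhoods, in the spirit of the Runge tubes of Forstnerič and Wold [FW].

**Proposition 7.1.** *A countable CW complex $K$ that is a homotopy retract of a connected Stein Oka manifold $S$ is homotopy equivalent to a Stein Oka manifold.*

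*Proof.* Replace $S$ by the total space of its normal bundle in a Euclidean embedding. Then $TS$ is holomorphically trivial. Put $n=\dim S$, choose a proper holomorphic embedding $\iota:S\to\mathbb C^a$, and set $Y=S\times\mathbb C^{a}\times\mathbb C^n$.

Choose maps $i:K\to S=S\times\{0\}\subset Y$ and $r:Y\to K$ with $ri\simeq\mathrm{id}$. By (O1), $ir|_S$ is homotopic to a holomorphic map $e:S\to S$. Then $j=(e,\iota,0):S\to Y$ is a proper embedding. If $\nu$ is the normal bundle of $(e,\iota)$, then the normal bundle of $j$ is
$$\nu\oplus\mathcal O^n\cong\nu\oplus TS\cong(e,\iota)^*T(S\times\mathbb C^a),$$
which is trivial. By the Docquier–Grauert tubular neighbourhood theorem, $j$ extends to a biholomorphism $J$ from a neighbourhood of $S\times\{0\}$ in $Y$ onto a neighbourhood of $j(S)$ in $Y$.

We take the $X_k$ to be open sublevel sets of a fixed strictly psh exhaustion of $Y$. Given $X_k$, let $L$ be the $\mathcal O(S)$-hull of the projection of $\overline{X_k}$ to $S$. The set $j(L)$ has an $\mathcal O(Y)$-convex compact neighbourhood $N$ in the image of $J$. For small $\mu>0$,
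$$J_k(x,y)=J(x,\mu y)$$
is an open embedding near $\overline{X_k}$, with $J_k(\overline{X_k})\subset N$. On $\overline{X_k}$ it is homotopic in $Y$ to $ir$.

The domain $J_k(X_k)$ is Runge in $Y$. Indeed, $X_k$ and its fibre dilates are Runge in $Y$. So the functions $\phi\circ J^{-1}$, with $\phi\in\mathcal O(Y)$, are dense in $\mathcal O(J_k(X_k))$. Each is holomorphic near $N$, hence is a uniform limit on $N$ of elements of $\mathcal O(Y)$.

Choose a finite subcomplex $K_k\subset K$ containing $r(\overline{X_k})$, the first $k$ cells of $K$, and the track on $K_{k-1}$ of the homotopy $ri\simeq\mathrm{id}$. For the map $f$ of the current task, approximate $J_k\circ f$ closely on $Q$ by an entire map $g$ into the Oka manifold $Y$. Then choose $X_{k+1}$ so large that it contains $g(Q')$, $i(K_k)$, and the track on $\overline{X_k}$ of the homotopy $J_k\simeq ir$.

Let $X$ be the direct limit of the embeddings $J_k:X_k\to X_{k+1}$. It is an increasing union of Stein manifolds, each Runge in the next, so it is Stein. All tasks are solved, so it is Oka. Interleaving with the maps $X_k\xrightarrow{r}K_k\xrightarrow{i}X_{k+1}$ gives $X\simeq K$. ∎

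*Proof of Theorem 3.1.* By Propositions 5.2 and 6.2, $K$ is a homotopy retract of a connected Stein Oka manifold. Apply Proposition 7.1. This also completes the proofs of Theorem B and Corollary C. ∎
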